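\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand\e{{\rm e}}
\newcommand\dd{{\rm d}}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\TT{{\mathbb T}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\CC{{\mathbb C}}
\newcommand\NN{{\mathbb N}}
\newcommand\cE{{\mathcal E}}
\newcommand\cN{{\mathcal N}}
\newcommand\cB{{\mathcal B}}
\newcommand\eps{\varepsilon}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\DeclareMathOperator{\dist}{dist}
\def\Re{\mathop{\mathrm{Re}}}

\title{The Batchelor Scale for Generic Transport Noise}
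\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the almost sure decay of a passive scalar on $\TT^d$ stirred by finitely many white-in-time vector fields, without assuming translation invariance. For almost every family of $n\geq 6d$ real-analytic divergence-free fields, the top Lyapunov exponent lies between $-|\log\nu|^C$ and $-c$, for all diffusivities $\nu$ outside a set that is thinner at the origin than any power. The scalar thus settles at the Batchelor scale $\sqrt\nu$, up to logarithms. For a dense set of families we remove both the logarithm and the exceptional set, which proves the Batchelor scale conjecture for them. The main step is to show that an arbitrarily weak noise with $6d$ modes prevents anomalously fast decay in any band-limited flow.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Dissipation Rates and the Batchelor Scale}

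Let $d\geq2$, let $\TT^d=(\RR/2\pi\ZZ)^d$ carry its normalised volume, and let $H$ be the space of real mean-free functions in $L^2(\TT^d)$, with norm $\|\cdot\|$. A scalar $f(t)\in H$ that is carried by an incompressible flow $u$ and diffuses with diffusivity $\nu>0$ solves
\[
\partial_tf+u\cdot\nabla f=\nu\Delta f\;.
\]
The energy balance ties its rate of decay to the width $\ell(t)=\|f(t)\|/\|\nabla f(t)\|$ of its filaments:
\begin{equation}\label{eq:filament}
\frac1t\log\frac{\|f(0)\|}{\|f(t)\|}=\frac\nu t\int_0^t\frac{\dd s}{\ell(s)^2}\;.
\end{equation}
Batchelor \cite{Bat59} predicted that in a smooth chaotic flow, stretching and diffusion balance at the length $\sqrt\nu$. By \eqref{eq:filament}, the long-time decay rate should then stay away from both zero and infinity as $\nu\to0$. This is the \emph{Batchelor scale conjecture}, put forward by Miles and Doering \cite{MD18} and stated in terms of Lyapunov exponents in \cite{HPRY24,CC25}.

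One half of the conjecture is a quantitative form of enhanced dissipation. Necessary and sufficient conditions for enhanced dissipation were found in \cite{CKRZ08} for steady flows and in \cite{CHV25} for transport noise, and decay at a rate independent of $\nu$ is known for large classes of random flows \cite{BBPS21,GY21,LTZ24}. The other half says that the scalar cannot disappear too quickly, and much less is known about it. Deterministic flows can produce superexponential decay \cite{Row25}. For the stochastic Navier--Stokes equations with non-degenerate forcing, \cite{HPRY24} bounds the rate by $\nu^{-q}$ for every $q>3$. A bound independent of $\nu$ was obtained by Chemnitz and Chemnitz \cite{CC25} for two particular white-in-time flows, and then by Stacy \cite{Sta26} for every white-in-time flow on $\TT^2$ made of finitely many independent Fourier modes.

The proofs in \cite{CC25,Sta26} rest on the translation invariance of the law of the noise. The purpose of this article is to treat the setting of \cite{CHV25}, in which the vector fields have no symmetry at all.

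\subsection{Generic Transport Noise}
Given a family $\Sigma=(\sigma_1,\dots,\sigma_n)$ of smooth divergence-free vector fields and independent standard Brownian motions $W^1,\dots,W^n$, we consider the Stratonovich equation
\begin{equation}\label{eq:SPDE}
\dd f+\sum_{k=1}^n\sigma_k\cdot\nabla f\circ\dd W^k_t=\nu\Delta f\,\dd t\;,\qquad f(0)=f_0\in H\;.
\end{equation}
Composition with the stochastic flow of $\Sigma$ turns \eqref{eq:SPDE} into a parabolic equation with smooth random coefficients \cite{Kun90}. For $\nu>0$, the solution operators $\Phi_t$, $t>0$, therefore form a cocycle of Hilbert--Schmidt contractions of $H$. By Kingman's theorem, the top Lyapunov exponent
\[
\lambda_\nu(\Sigma)=\lim_{t\to\infty}\frac1t\log\|\Phi_t\|=\lim_{t\to\infty}\frac1t\EE\log\|\Phi_t\|\in[-\infty,0]
\]
exists almost surely and is deterministic. The conjecture asks for $-C\leq\lambda_\nu\leq-c<0$ as $\nu\to0$.

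To speak of a typical family, we draw its Fourier coefficients at random, once and for all. For each pair of frequencies $\pm m\in\ZZ^d$, let $p$ run through an orthonormal basis of $m^\perp$, and list the non-zero fields $p\cos(m\cdot x)$, $p\sin(m\cdot x)$ as $\{v_\iota\}$, with frequencies $m_\iota$. Fix $\rho,h>0$ and a family $\Sigma^0$ whose Fourier coefficients are $o(\e^{-\rho|m|_\infty})$. We denote by $\mu$ the law of
\begin{equation}\label{eq:prior}
\sigma_k=\sigma_k^0+h\sum_\iota\e^{-\rho|m_\iota|_\infty}U_{k,\iota}\,v_\iota\;,\qquad k=1,\dots,n\;,
\end{equation}
where the $U_{k,\iota}$ are independent and uniform on $[-1,1]$. Every real-analytic family can serve as $\Sigma^0$ if $\rho$ is small enough, and $h$ may be as small as we wish. The symbols $\PP$ and $\EE$ always refer to the Brownian motions only.

\begin{theorem}\label{thm:generic}
Let $n\geq6d$. There is an exponent $C_d$, depending only on $d$, with the following property. For $\mu$-almost every $\Sigma$, there exist $c>0$ and a Borel set $\cN\subset(0,1)$ such that $|\cN\cap(0,r)|=O(r^q)$ as $r\to0$ for every $q$, and
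\begin{equation}\label{eq:main}
-|\log\nu|^{C_d}\leq\lambda_\nu(\Sigma)\leq-c\;,\qquad\forall\,\nu\in(0,1)\setminus\cN\;.
\end{equation}
Moreover, for every sufficiently small $\nu$,
\begin{equation}\label{eq:prob}
\mu\bigl\{\Sigma:\lambda_\nu(\Sigma)<-|\log\nu|^{C_d}\bigr\}\leq\e^{-|\log\nu|^2}\;.
\end{equation}
\end{theorem}

\begin{remark}\label{rem:scale}
The proof applies to each fixed datum $f_0\in H\setminus\{0\}$, with $\cN$ depending on $f_0$. Through \eqref{eq:filament}, it shows that for $\mu$-almost every $\Sigma$ and all $\nu\notin\cN$,
\[
\frac c\nu\leq\liminf_{t\to\infty}\frac1t\,\EE\int_0^t\frac{\dd s}{\ell(s)^2}\leq\frac{|\log\nu|^{C_d}}\nu\;.
\]
Also, by \eqref{eq:prob} and the Borel--Cantelli lemma, almost every $\Sigma$ satisfies \eqref{eq:main} at $\nu=1/k$ for all large integers $k$.
\end{remark}

\subsection{A Uniform Bound without Translation Invariance}
Theorem~\ref{thm:generic} is deduced from an estimate that is uniform in $\nu$. Fix an integer $N\geq2$. For $i\in\{1,\dots,d\}$ write $i'=i+1$ modulo $d$, and let $J$ be the set of the $3d$ frequencies $j$ below, with polarisations $p_j\perp j$:
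\begin{equation}\label{eq:modes}
j=Ne_i+se_{i'}\;,\qquad p_j=Ne_{i'}-se_i\;,\qquad s\in\{-1,0,1\}\;.
\end{equation}
Let $\eta_1,\dots,\eta_{6d}$ be the shear flows $p_j\cos(j\cdot x)$ and $p_j\sin(j\cdot x)$, $j\in J$, and put $\eta_k=0$ for $k>6d$. We say that a field $v$ has degree at most $R$ if $\hat v(m)=0$ for $|m|_\infty>R$. We write $|v|_*=\sum_m(1+|m|)|\hat v(m)|$ and $|\Sigma|_*=\sum_k|\sigma_k|_*$.

\begin{theorem}\label{thm:uniform}
Let $n\geq6d$, $R,M\geq1$, $N\geq52dR$ and $\eps\in(0,1]$. Let $\tau_1,\dots,\tau_n$ be divergence-free fields of degree at most $R$, and let $u_t$ be a progressively measurable process of such fields, with $|u_t|_*+\sum_k|\tau_k|_*\leq M$. For $\nu\in[0,1]$ and $f_0\in H\setminus\{0\}$, let $f$ solve
\begin{equation}\label{eq:drift}
\dd f+u_t\cdot\nabla f\,\dd t+\sum_{k=1}^n(\tau_k+\eps\eta_k)\cdot\nabla f\circ\dd W^k_t=\nu\Delta f\,\dd t\;,\qquad f(0)=f_0\;.
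\end{equation}
Then, with $K=(MN)^C\eps^{-CR/N}$ and $C$ depending only on $d$,
\begin{equation}\label{eq:uniform}
\EE\log\|f(t)\|\geq\EE\log\|\e^{\Delta/4N^2}f(t)\|\geq\log\|\e^{\Delta/4N^2}f_0\|-Kt\;,\qquad\forall\,t\geq0\;,
\end{equation}
and $\limsup_{t\to\infty}t^{-1}\log\|\e^{\Delta/4N^2}f(t)\|\geq-K$ almost surely.
\end{theorem}

\begin{remark}
No structure is required of $u$ or of the $\tau_k$. The drift may be a cellular flow, an ABC flow, or a bounded solution of a Galerkin truncation of the Navier--Stokes equations. It may even be a feedback control that observes $f$ and tries to dissipate it as fast as possible. Choosing $\tau_1=\dots=\tau_{6d}=0$ covers an arbitrary band-limited transport noise to which the $\eps\eta_k$ are added as an independent noise.
\end{remark}

In particular, we obtain the conjecture itself on a dense set.

\begin{theorem}\label{thm:dense}
Let $n\geq6d$. The families $\Sigma$ for which there exist $0<c<C$ with
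\[
-C\leq\lambda_\nu(\Sigma)\leq-c\;,\qquad\forall\,\nu\in(0,1]\;,
\]
are $C^\infty$-dense among all families of $n$ smooth divergence-free vector fields.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:generic} falls short of the conjecture by the logarithm and by the set $\cN$. We do not know whether either can be removed for almost every $\Sigma$, nor whether a uniform lower bound holds for every $\Sigma$. We make no claim that the number $6d$ is optimal.
\end{remark}

\subsection{Plan of the Article and Main Ideas}
As in \cite{CC25,Sta26}, we apply It\^o's formula to the logarithm of a norm that sees mostly low frequencies. Those works use the projection onto a finite set of modes. The modes outside of this set may be arbitrarily large, and the point of \cite{Sta26} is that, for independent Fourier modes and a well-chosen set, their contribution to the drift is non-negative by the Cauchy--Schwarz inequality. This inequality can be an equality, so it leaves no room for the terms of indefinite sign that an inhomogeneous noise or a drift creates.

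In Section~\ref{sec:uniform} we replace the projection by a Gaussian weight, and keep the remainder in Cauchy--Schwarz. It is a sum of squares, which measures how far $f$ is from being an eigenvector of each of the operators $\e^{-ij\cdot x}p_j\cdot\nabla$, $j\in J$, on a half-space of frequencies. These operators do not commute, so the squares cannot all be small. Going around a parallelogram in $\ZZ^d$ makes this quantitative, and yields a gain that grows exponentially in the frequency. The gain absorbs the diffusion and every perturbation of lower degree.

The constant $K$ is polynomial in $N$ as soon as $N\geq R\,|\log\eps|$. Hence every analytic family lies within $2\nu^2$ of one whose exponent is at least $-|\log\nu|^C$. In Section~\ref{sec:generic} we pass from this nearby family to most families. Diffusion keeps \eqref{eq:SPDE} well posed for \emph{complex} vector fields whose imaginary parts have size $\nu$, and $\EE\log\|f(t)\|$ is subharmonic along complex lines of such fields. Potential theory then spreads a lower bound from one point to most points. The use of subharmonicity to bound Lyapunov exponents from below goes back to Herman \cite{Her83}, and Avila \cite{Avi11} used it to prove density and prevalence results for cocycles.

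The upper bound in \eqref{eq:main} is of a known type: it follows the two-point approach of \cite{DKK04,BBPS21,GY21}, in the form of the weighted Poincar\'e inequalities of \cite{CDG24,Row24}. Section~\ref{sec:upper} gives a short proof under a condition that we show to be generic, and completes the proofs of the theorems.

\section{A Uniform Lower Bound}\label{sec:uniform}
This section contains the proof of Theorem~\ref{thm:uniform}. Throughout it, the constants $C,c>0$ depend only on $d$, and
\[
\sigma_k=\tau_k+\eps\eta_k\;,\qquad\theta=\frac{dR}N\in\Bigl[\frac1N,\frac1{52}\Bigr]\;.
\]

\subsection{The Weighted Energy}
Let $w(m)=\exp(-|m|^2/2N^2)$. We use the same letter for the Fourier multiplier, and set
\[
\cE(f)=\la f,wf\ra=\|\e^{\Delta/4N^2}f\|^2\;.
\]
For fixed $f\in H\setminus\{0\}$, consider the following quadratic form on real vector fields:
\[
Q(v)=\frac{\la wf,(v\cdot\nabla)^2f\ra+\la v\cdot\nabla f,w(v\cdot\nabla f)\ra}{\cE(f)}-2\,\frac{\la wf,v\cdot\nabla f\ra^2}{\cE(f)^2}\;.
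\]
The It\^o form of \eqref{eq:drift} holds in $H^{-2}$, on which $\cE$ is smooth. As long as $\cE(f)>0$, we therefore have
\begin{equation}\label{eq:ito}
\dd\log\cE(f)=\Psi\,\dd t-2\sum_k\frac{\la wf,\sigma_k\cdot\nabla f\ra}{\cE(f)}\,\dd W^k_t\;,
\end{equation}
where
\[
\Psi=\sum_kQ(\sigma_k)-2\,\frac{\la wf,u_t\cdot\nabla f\ra+\nu\la\nabla f,w\nabla f\ra}{\cE(f)}\;.
\]

\begin{proposition}\label{prop:drift}
For every $f\in H\setminus\{0\}$, one has $\Psi\geq-2K$.
\end{proposition}

Since $\Psi$ is invariant under scaling of $f$, we assume in the proof that $\cE(f)=1$. We use the notation
\[
y(m)=\frac{|m|_\infty}N\;,\qquad x(m)=w(m)^{1/2}|\hat f(m)|\;,\qquad P(\alpha)=\sum_m\e^{\alpha y(m)}x(m)^2\;.
\]
Thus $x^2$ is a symmetric probability measure on $\ZZ^d$ with Gaussian tails. The function $P$ is finite and non-decreasing, $P(0)=1$, and $P(\alpha)P(\alpha')\leq P(\alpha+\alpha')$ for $\alpha,\alpha'\geq0$ by H\"older's inequality. Polynomial factors will be absorbed by means of
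\begin{equation}\label{eq:poly}
1+y\leq\theta^{-1}\e^{\theta y}\leq N\e^{\theta y}\;,\qquad y\geq0\;.
\end{equation}

\subsection{A Sum of Squares}
For $j\in J$, put
\[
c_j(m)=p_j\cdot m\;,\qquad\delta_j(m)=w(m)-w(m+j)\;,\qquad\Gamma_j=\{m:\delta_j(m)>0\}\;.
\]
Note that $c_j(m+j)=c_j(m)$. The next lemma is a weighted version of the key lemma of \cite{Sta26}, with the remainder retained.

\begin{lemma}\label{lem:squares}
For every $j\in J$ there exists $\zeta_j\in\CC$ such that
\[
Q\bigl(p_j\cos(j\cdot x)\bigr)+Q\bigl(p_j\sin(j\cdot x)\bigr)\geq G_j-\sum_mc_j(m)^2x(m)^2\;,
\]
where
\[
G_j=\sum_{m\in\Gamma_j}\delta_j(m)\,\bigl|c_j(m)\hat f(m+j)-\zeta_j\hat f(m)\bigr|^2\;.
\]
\end{lemma}

\begin{proof}
We drop the index $j$ from $p,c,\delta,\Gamma$. The squares of the two transport operators add up to $(p\cdot\nabla)^2$. Their actions on $f$ are the real and imaginary parts of $\e^{ij\cdot x}p\cdot\nabla f$, whose Fourier coefficient at $m+j$ is $ic(m)\hat f(m)$. The left-hand side therefore equals
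\begin{equation}\label{eq:pair}
-\sum_mc(m)^2\delta(m)|\hat f(m)|^2-2\,\Bigl|\sum_mc(m)w(m+j)\overline{\hat f(m+j)}\hat f(m)\Bigr|^2\;.
\end{equation}
The involution $m\mapsto-m-j$ changes the signs of $c$ and $\delta$, and exchanges $w(m)$ with $w(m+j)$. Since $f$ is real, it also exchanges $\hat f(m)$ with $\overline{\hat f(m+j)}$. Pairing each $m\in\Gamma$ with its image, and noting that the terms with $\delta(m)=0$ cancel, we rewrite \eqref{eq:pair} as
\begin{equation}\label{eq:pair2}
\sum_{m\in\Gamma}c(m)^2\delta(m)\bigl(|\hat f(m+j)|^2-|\hat f(m)|^2\bigr)-2|z|^2\;,\qquad z=\sum_{m\in\Gamma}c(m)\delta(m)\overline{\hat f(m)}\hat f(m+j)\;.
\end{equation}
Since $|j|^2\leq N^2+1$, we have
\[
w(m+j)+w(m-j)\geq2\e^{-|j|^2/2N^2}w(m)\geq w(m)\;,
\]
and so $(w(m)-w(m+j))_++(w(m)-w(m-j))_+\leq w(m)$. Multiplying by $|\hat f(m)|^2$, summing, and using the symmetry $m\mapsto-m$ gives $\sum_\Gamma\delta|\hat f|^2\leq\frac12$. With $\zeta_j=2z$, expanding the square now yields
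\[
G_j\leq\sum_{m\in\Gamma}c(m)^2\delta(m)|\hat f(m+j)|^2-4|z|^2+2|z|^2\;.
\]
The claim follows from \eqref{eq:pair2} and $\delta\leq w$.
\end{proof}

\subsection{Coercivity from Non-Commutativity}
The following estimate is the core of the article. We write $G=\sum_{j\in J}G_j$.

\begin{lemma}\label{lem:coercive}
Whatever the values of the $\zeta_j$, one has $P(1-9\theta)\leq CN^{2d+6}(G+1)$.
\end{lemma}

\begin{proof}
Let $m$ be a point at which $\e^{(1-8\theta)y(\cdot)}x(\cdot)^2$ is maximal, and write
\[
y=y(m)\;,\qquad r=\e^{y/2}\;,\qquad\beta=\e^{\theta y}\;.
\]
Since $\sum_l\e^{-\theta y(l)}\leq C(N/\theta)^d\leq CN^{2d}$, it is enough to show that $\e^{(1-8\theta)y}x(m)^2\leq CN^6(G+1)$. This is clear if $y$ is bounded by a constant $y_0$. We thus assume $y\geq y_0$, with $y_0$ large, and prove that
\begin{equation}\label{eq:goal}
r\,x(m)\leq CN^3\beta^4\sqrt G\;.
\end{equation}

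\medskip
\emph{Step 1: choice of two modes.}
Replacing $m$ by $-m$ if necessary, we find $i$ with $m_i=|m|_\infty>0$. Choose $s\in\{-1,1\}$ with $2Nm_{i'}\neq sm_i$, and let
\[
j=Ne_i\;,\qquad j'=Ne_i+se_{i'}\;.
\]
By \eqref{eq:modes} we have $p_j\cdot j'=sN=-p_{j'}\cdot j$. Hence
\begin{equation}\label{eq:bracket}
D:=c_j(m)c_{j'}(m-j)-c_{j'}(m)c_j(m-j')=sN(p_j+p_{j'})\cdot m=sN(2Nm_{i'}-sm_i)
\end{equation}
is a non-zero integer.

\medskip
\emph{Step 2: six approximate relations.}
Let $l\in\{m,\,m-j,\,m-j',\,m-j-j'\}$ and $a\in\{j,j'\}$. Then $|l\cdot a-N^2y|\leq Ny+CN^2$. Since $w(l)/w(l+a)=\exp((2l\cdot a+|a|^2)/2N^2)$ and $\theta\geq1/N$, we get
\begin{equation}\label{eq:ratio}
\frac r{C\beta}\leq\Bigl(\frac{w(l)}{w(l+a)}\Bigr)^{1/2}\leq C\beta r\;.
\end{equation}
If $y_0$ is large enough, the left-hand side exceeds $2$, so that $l\in\Gamma_a$ and $\delta_a(l)\geq w(l)/2$. By \eqref{eq:poly}, we also have $|c_a(l)|\leq CN^3\beta$. Now set
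\[
F=w(m)^{1/2}\hat f\;,\qquad\Delta_a(l)=c_a(l)F(l+a)-\zeta_aF(l)\;,
\]
so that $|F(m)|=x(m)$. The definition of $G$ gives $|\Delta_a(l)|^2\leq2G\,w(m)/w(l)$, and \eqref{eq:ratio} then shows that
\begin{equation}\label{eq:errors}
|\Delta_a(m)|\leq C\sqrt G\;,\qquad|\Delta_a(m-a)|\leq\frac{C\beta}r\sqrt G\;,\qquad|\Delta_a(m-j-j')|\leq\frac{C\beta^2}{r^2}\sqrt G\;.
\end{equation}

\medskip
\emph{Step 3: the size of $\zeta_j$ and $\zeta_{j'}$.}
We may assume that $r\,x(m)>\sqrt G$, since otherwise \eqref{eq:goal} holds. As $y(m+a)\geq y(m)$, the choice of $m$ implies $x(m+a)\leq x(m)$. By \eqref{eq:ratio}, this gives $|F(m+a)|\leq C\beta r\,x(m)$. The first bound in \eqref{eq:errors} thus yields $|\zeta_a|\,x(m)\leq C\sqrt G+CN^3\beta^2r\,x(m)$, and therefore
\begin{equation}\label{eq:zeta}
|\zeta_a|\leq CN^3\beta^2r\;,\qquad a\in\{j,j'\}\;.
\end{equation}

\medskip
\emph{Step 4: the parallelogram.}
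Let $l=m-j-j'$. Using $c_j(m-j)=c_j(m)$ and $c_{j'}(l)=c_{j'}(m-j)$, we obtain
\[
c_{j'}(m-j)\Delta_j(m-j)+\zeta_j\Delta_{j'}(l)=c_j(m)c_{j'}(m-j)F(m)-\zeta_j\zeta_{j'}F(l)\;.
\]
Exchange $j$ and $j'$, and subtract. The terms containing $F(l)$ cancel, and the right-hand side becomes $DF(m)$. Since $|D|\geq1$, the bounds \eqref{eq:errors} and \eqref{eq:zeta} give
\[
x(m)\leq CN^3\beta\cdot\frac\beta r\sqrt G+CN^3\beta^2r\cdot\frac{\beta^2}{r^2}\sqrt G\;,
\]
which implies \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}
The terms involving $\tau_k$, $u_t$ and $\nu$ are estimated without using any cancellation.

\begin{lemma}\label{lem:perturb}
One has
\[
\Bigl|\Psi-\eps^2\sum_kQ(\eta_k)\Bigr|\leq CM^2N^6\bigl(P(4\theta)+\eps P(\tfrac12+4\theta)\bigr)\;.
\]
\end{lemma}

\begin{proof}
Say that a field $v$ of degree at most $N$ has type $(\Lambda,\alpha)$, with $\alpha\in[0,1]$, if
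\[
\sum_l|\hat v(l)|\,\sup_m\,|m|\Bigl(\frac{w(m+l)}{w(m)}\Bigr)^{1/2}\e^{-\alpha y(m)}\leq\Lambda\;.
\]
In Fourier variables, $w^{1/2}(v\cdot\nabla)w^{-1/2}$ is then a sum of shifts by vectors $l$ with $|l|_\infty\leq N$, preceded by multipliers that are bounded by $\Lambda_l\e^{\alpha y}$, where $\sum_l\Lambda_l\leq\Lambda$. Each such shift changes $y$ by at most $1$. If $v'$ has type $(\Lambda',\alpha')$, the Cauchy--Schwarz inequality therefore gives
\begin{gather*}
|\la wf,v\cdot\nabla f\ra|\leq C\Lambda P(\alpha)\;,\\
|\la wf,v\cdot\nabla(v'\cdot\nabla f)\ra|+|\la v\cdot\nabla f,w(v'\cdot\nabla f)\ra|\leq C\Lambda\Lambda'P(\alpha+\alpha')\;.
\end{gather*}
Consequently the symmetric bilinear form associated with $Q$ satisfies $|Q(v,v')|\leq C\Lambda\Lambda'P(\alpha+\alpha')$.

We have $(w(m+l)/w(m))^{1/2}\leq\exp(|m\cdot l|/2N^2)$. The exponent is at most $\theta y(m)/2$ if $|l|_\infty\leq R$, and at most $(\frac12+\theta)y(m)$ if $\pm l\in J$. Moreover $|m|\leq CN^2\e^{\theta y(m)}$ by \eqref{eq:poly}. Hence a field $v$ of degree at most $R$ has type $(CN^2|v|_*,2\theta)$, and each $\eta_k$ has type $(CN^3,\frac12+2\theta)$. It remains to expand
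\[
Q(\sigma_k)=\eps^2Q(\eta_k)+2\eps Q(\eta_k,\tau_k)+Q(\tau_k)\;,
\]
and to note that $|\la wf,u_t\cdot\nabla f\ra|\leq CMN^2P(2\theta)$ and $\nu\la\nabla f,w\nabla f\ra\leq CN^4P(2\theta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:drift}]
By \eqref{eq:poly}, we have $\sum_mc_j(m)^2x(m)^2\leq CN^6P(2\theta)$. Combining Lemmas~\ref{lem:squares}, \ref{lem:coercive} and~\ref{lem:perturb} then gives $\Psi\geq\sum_m\psi(y(m))x(m)^2$, where
\[
\psi(y)=c\,\eps^2N^{-2d-6}\e^{(1-9\theta)y}-CM^2N^6\e^{4\theta y}\bigl(1+\eps\e^{y/2}\bigr)\;.
\]
In terms of $q=\eps\e^{y/2}$, this reads
\[
\psi=cN^{-2d-6}q^2(q/\eps)^{-18\theta}-CM^2N^6(q/\eps)^{8\theta}(1+q)\;.
\]
If $q\geq1$ and $\psi<0$, then $q^{1-26\theta}\leq CM^2N^{2d+12}\eps^{-26\theta}$. Since $26\theta\leq\frac12$, it follows that $\psi\geq0$ unless $q\leq q_*:=(MN)^C\eps^{-52\theta}$. For $q\leq q_*$ we discard the positive term, and find
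\[
\psi\geq-CM^2N^6(q_*/\eps)^{8\theta}q_*\geq-(MN)^C\eps^{-C\theta}\;.
\]
As $x^2$ is a probability measure and $\theta=dR/N$, this is the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Take $\|f_0\|=1$ and write $\cE_t=\cE(f(t))$. Then $\cE_0>0$ and $\cE_t\leq\|f(t)\|^2\leq1$. For large $b$, let $T_b$ be the first time at which $\cE_t=\e^{-b}$. The stochastic integrand in \eqref{eq:ito} is bounded up to time $T_b$, so Proposition~\ref{prop:drift} gives
\[
\log\cE_0-2Kt\leq\EE\log\cE_{t\wedge T_b}\leq-b\,\PP(T_b\leq t)\;.
\]
Hence $T_b\to\infty$ almost surely, and \eqref{eq:uniform} follows from Fatou's lemma. Moreover, \eqref{eq:ito} now holds for all times, so that $\log\cE_t\geq\log\cE_0-2Kt+Z_t$ for a continuous local martingale $Z$ with $Z_0=0$. Being a time-changed Brownian motion, $Z$ either converges or returns to zero at arbitrarily large times. In both cases $\limsup_{t\to\infty}Z_t/t\geq0$, which proves the last assertion.
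\end{proof}

\section{From a Dense Set to Almost Every Noise}\label{sec:generic}
In this section, the constants may depend on $d,n,\rho,h$ and $\Sigma^0$, and $\nu$ is small in terms of these. We fix $f_0\in H$ with $\|f_0\|=1$, write $f^\Sigma$ for the solution of \eqref{eq:SPDE}, and set
\[
\gamma_\nu(\Sigma)=\liminf_{T\to\infty,\;T\in\NN}\;-\frac1T\,\EE\log\|f^\Sigma(T)\|\;.
\]
Clearly $\lambda_\nu\geq-\gamma_\nu$. Both are Borel functions of $(\Sigma,\nu)$, because solutions depend continuously on these parameters. Our goal is the following estimate.

\begin{proposition}\label{prop:generic}
There is $C_d$, depending only on $d$, such that $\mu\{\gamma_\nu>|\log\nu|^{C_d}\}\leq\e^{-|\log\nu|^2}$ for all sufficiently small $\nu$.
\end{proposition}

\subsection{Complex Vector Fields}
Let $\Sigma^{\leq L}$ denote the truncation of $\Sigma$ to the frequencies $|m|_\infty\leq L$. Choose $M\geq1$ such that $|\Sigma|_*\leq M$ for all $\Sigma$ of the form \eqref{eq:prior}. We call a family of smooth complex divergence-free fields \emph{admissible} if it can be written as $\Sigma_1+\Sigma_2$, where $\Sigma_1$ is real, $|\Sigma_1|_*\leq M$ and $|\Sigma_2|_*\leq\nu$. For such families we interpret \eqref{eq:SPDE} as the It\^o equation
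\begin{equation}\label{eq:complex}
\dd f=\Bigl(\nu\Delta+\frac12\sum_k(\sigma_k\cdot\nabla)^2\Bigr)f\,\dd t-\sum_k\sigma_k\cdot\nabla f\,\dd W^k_t\;,
\end{equation}
and, for a fixed time $T$, we define
\[
V(\Sigma)=\frac T2-\EE\log\|f^\Sigma(T)\|\;.
\]
We need two lemmas, whose proofs are given in Appendix~\ref{app}.

\begin{lemma}\label{lem:holo}
For admissible $\Sigma$, equation \eqref{eq:complex} is well posed and $\EE\|f^\Sigma(T)\|^2\leq\e^T$, so that $V(\Sigma)\geq0$. If $\Sigma+z\Sigma'$ is admissible for all $|z|<A$, then $z\mapsto f^{\Sigma+z\Sigma'}(T)$ is holomorphic on this disc with values in $L^2(\Omega;L^2)$, and $z\mapsto V(\Sigma+z\Sigma')$ is superharmonic or identically $+\infty$.
\end{lemma}

\begin{lemma}\label{lem:potential}
Let $\cB\subset\RR^D$ be a box with its uniform probability measure, let $\xi_0\in\cB$, and let $A\geq4$. Let $U:\cB\to[0,\infty]$ be a Borel function with $U(\xi_0)<\infty$. Suppose that, for every $\xi\in\cB$, the function $t\mapsto U(\xi_0+t(\xi-\xi_0))$ extends from $[0,1]$ to a non-negative superharmonic function on the disc $\{|z|<A\}$. Then, with an absolute constant $C$,
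\[
\|U\|_{L^q(\cB)}\leq\Bigl(1+C\,\frac{q+\log D}{\log A}\Bigr)U(\xi_0)\;,\qquad\forall\,q\geq1\;.
\]
\end{lemma}

\subsection{Proof of Proposition~\ref{prop:generic}}
We identify a family with its coordinates in the basis $\{v_\iota\}$. For $L<L'$, the block $\Sigma^{\leq L'}-\Sigma^{\leq L}$ is independent of $\Sigma^{\leq L}$ under $\mu$, and uniformly distributed on a box $\cB(L,L')$ of dimension at most $C(L')^d$. If $L$ is large enough, the assumption on $\Sigma^0$ ensures that
\begin{equation}\label{eq:tail}
0\in\cB(L,L')\;,\qquad|\Sigma^{\leq L'}-\Sigma^{\leq L}|_*\leq|\Sigma-\Sigma^{\leq L}|_*\leq\e^{-\rho L/2}\;,
\end{equation}
for all $\Sigma$ of the form \eqref{eq:prior}. We choose
\[
R=\bigl\lceil(1+4/\rho)|\log\nu|\bigr\rceil\;,\qquad N=R^2\;,\qquad\eps=\nu^3\;,
\]
and write $\eta=(\eta_1,\dots,\eta_n)$. Then $\e^{-\rho R/2}\leq\nu^2$ and $|\eps\eta|_*\leq CN^2\eps\leq\nu^2$.

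\medskip
\emph{Step 1: a good family nearby.}
Theorem~\ref{thm:uniform} applies to $\Sigma^{\leq R}+\eps\eta$. Since $\eps^{-R/N}\leq\e^3$, its constant satisfies $1\leq K\leq(MN)^{C'}$, where $C'$ depends only on $d$. Using $\|\e^{\Delta/4N^2}f_0\|\geq\|\e^{\Delta}f_0\|$, we obtain
\begin{equation}\label{eq:good}
V(\Sigma^{\leq R}+\eps\eta)\leq B_T:=2KT-\log\|\e^\Delta f_0\|\;,
\end{equation}
for every $\Sigma$ of the form \eqref{eq:prior}.

\medskip
\emph{Step 2: the frequencies up to $N$.}
Fix $\Sigma^{\leq R}$, and let $\cB'$ be the smallest box containing both $\cB=\cB(R,N)$ and $\eps\eta$. As $0\in\cB$, the two boxes differ in at most $6d^2$ sides. Each of these has length $2h\e^{-\rho N}$ in $\cB$ and is lengthened by at most $1$. Hence $|\cB'|\leq\e^q|\cB|$ for some $q$ with $N\leq q\leq CN$.

Every $\xi\in\cB'$ satisfies $|\xi|_*\leq C\nu^2$. The family $\Sigma^{\leq R}+\eps\eta+z(\xi-\eps\eta)$ is therefore admissible for $|z|<4$. We apply Lemmas~\ref{lem:holo} and~\ref{lem:potential} to $U(\xi)=V(\Sigma^{\leq R}+\xi)$, with $\xi_0=\eps\eta$ and $A=4$. Together with \eqref{eq:good}, they give
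\[
\|U\|_{L^N(\cB)}\leq\|U\|_{L^q(\cB)}\leq\e\,\|U\|_{L^q(\cB')}\leq CNB_T\;.
\]
Integrating over $\Sigma^{\leq R}$, we conclude that $\|V(\Sigma^{\leq N})\|_{L^N(\mu)}\leq CNB_T$.

\medskip
\emph{Step 3: the higher frequencies.}
Let $L=2^lN$ with $l\geq0$, and put $A=\e^{\rho L/4}$. By \eqref{eq:tail} and $\e^{-\rho L/4}\leq\nu$, the family $\Sigma^{\leq L}+z\xi$ is admissible for $\xi\in\cB(L,2L)$ and $|z|<A$. We apply Lemma~\ref{lem:potential} with $\xi_0=0$, conditionally on $\Sigma^{\leq L}$, and find
\[
\|V(\Sigma^{\leq2L})\|_{L^N(\mu)}\leq\Bigl(1+C\,\frac{N+\log L}L\Bigr)\|V(\Sigma^{\leq L})\|_{L^N(\mu)}\;.
\]
The product of these factors over all $l\geq0$ is bounded independently of $N$. Hence
\begin{equation}\label{eq:trunc}
\sup_{l\geq0}\|V(\Sigma^{\leq2^lN})\|_{L^N(\mu)}\leq CNB_T\;.
\end{equation}

\medskip
\emph{Step 4: passage to the limit.}
The family $\Sigma^{\leq L}+z(\Sigma-\Sigma^{\leq L})$ is also admissible for $|z|<\e^{\rho L/4}$. By Lemma~\ref{lem:holo} and the Schwarz lemma,
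\[
\|f^\Sigma(T)-f^{\Sigma^{\leq L}}(T)\|_{L^2(\Omega;L^2)}\leq2\e^{T/2}\e^{-\rho L/4}\;.
\]
For real families one has $\log\|f(T)\|\leq0$, so Fatou's lemma gives $V(\Sigma)\leq\liminf_{l\to\infty}V(\Sigma^{\leq2^lN})$. By \eqref{eq:trunc} and Fatou's lemma again, $\|V\|_{L^N(\mu)}\leq CNB_T$. We divide by $T$ and let $T\to\infty$ to obtain
\[
\|\gamma_\nu\|_{L^N(\mu)}\leq CNK\;.
\]
Markov's inequality yields $\mu\{\gamma_\nu>\e\,CNK\}\leq\e^{-N}\leq\e^{-|\log\nu|^2}$. Since $N\leq C|\log\nu|^2$ and $K\leq(MN)^{C'}$, the proposition holds with $C_d=2C'+3$. \qed

\section{The Upper Bound and the Proofs of the Main Results}\label{sec:upper}
We call a smooth family $\Sigma$ \emph{non-degenerate} if there exists $c_0>0$ such that
\begin{equation}\label{eq:elliptic}
\sum_{k=1}^n\Bigl(\sigma_k(y)\cdot\xi+\frac{\sigma_k(x)-\sigma_k(y)}{\dist(x,y)}\cdot\zeta\Bigr)^2\geq c_0\bigl(|\xi|^2+|\zeta|^2\bigr)\;,
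\end{equation}
for all $x\neq y$ in $\TT^d$ and all $\xi,\zeta\in\RR^d$. This condition is open in the $C^1$ topology. Let $E$ be the finite-dimensional space of real divergence-free fields of degree at most $1$.

\begin{lemma}\label{lem:transversal}
Let $n\geq4d$ and let $\Sigma$ be smooth. Then $\Sigma+\Theta$ is non-degenerate for Lebesgue-almost every $\Theta\in E^n$.
\end{lemma}

\begin{proof}
If \eqref{eq:elliptic} fails for a family, then by compactness all of its members are annihilated by one of the linear functionals
\[
\sigma\mapsto\sigma(y)\cdot\xi+(\sigma(x)-\sigma(y))\cdot\zeta\;,\qquad\sigma\mapsto\sigma(y)\cdot\xi+(v\cdot\nabla\sigma)(y)\cdot\zeta\;,
\]
where $x\neq y$, $|v|=1$ and $|\xi|^2+|\zeta|^2=1$. These functionals are parametrised by two manifolds of dimension at most $4d-1$.

None of them vanishes on $E$. If $\xi\neq0$, this is seen on constant fields. If $\xi=0$, we look for $m\in\{0,1\}^d$, not parallel to $\zeta$, with $m\cdot(x-y)\notin2\pi\ZZ$ in the first case and $m\cdot v\neq0$ in the second. Some $e_i$ has the latter property. If it is parallel to $\zeta$, then one of $e_{i'}$ and $e_i+e_{i'}$ has both properties. With $p$ the projection of $\zeta$ onto $m^\perp$, the functional does not vanish on at least one of the fields $p\cos(m\cdot x)$ and $p\sin(m\cdot x)$.

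The pairs formed by a parameter and a $\Theta$ for which the functional annihilates every member of $\Sigma+\Theta$ thus form submanifolds of codimension $n$. Their dimension is at most $\dim E^n+4d-1-n<\dim E^n$, so their projections to $E^n$ are null sets.
\end{proof}

\begin{lemma}\label{lem:upper}
If $\Sigma$ is non-degenerate, there is $c>0$ such that, for all $\nu>0$ and $f_0\in H$,
\[
\EE\|f(t)\|^2\leq C_\nu\e^{-ct}\|f_0\|^2\;,\qquad\lambda_\nu(\Sigma)\leq-c/2\;.
\]
\end{lemma}

\begin{proof}
We first recall that, writing $|z|=\dist(z,0)$, every smooth function $\varphi$ on $\TT^d$ satisfies
\begin{equation}\label{eq:poincare}
\inf_{a\in\RR}\int|\varphi-a|^2\,\dd z\leq C\int|z|^2|\nabla\varphi|^2\,\dd z\;.
\end{equation}
Indeed, take for $a$ the average of $\varphi$ over the connected set $\{|z|>1\}$, and use the usual Poincar\'e inequality there. Then apply Hardy's inequality $\|\phi\|\leq\frac2d\||z|\nabla\phi\|$ to $\phi=\chi(\varphi-a)$, where $\chi$ equals $1$ on $\{|z|\leq1\}$ and is supported in $\{|z|<2\}$.

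By density, we may assume that $f_0$ is smooth, with $\|f_0\|=1$. The function $g(t,x,y)=\EE f(t,x)f(t,y)$ has zero mean and solves
\[
\partial_tg=\frac12\sum_kX_k^2g+\nu(\Delta_x+\Delta_y)g\;,\qquad X_k=\sigma_k(x)\cdot\nabla_x+\sigma_k(y)\cdot\nabla_y\;.
\]
In the variables $(y,z)=(y,x-y)$, one has $X_k=\sigma_k(y)\cdot\nabla_y+(\sigma_k(y+z)-\sigma_k(y))\cdot\nabla_z$. We use \eqref{eq:elliptic}, followed by \eqref{eq:poincare} in $z$ and the Poincar\'e inequality in $y$, to get
\[
\frac{\dd}{\dd t}\|g\|^2\leq-\sum_k\|X_kg\|^2\leq-c_0\iint\bigl(|\nabla_yg|^2+|z|^2|\nabla_zg|^2\bigr)\,\dd y\,\dd z\leq-2c\|g\|^2\;,
\]
with $c>0$ independent of $\nu$. Since $\EE|\hat f(t,m)|^2$ is a Fourier coefficient of $g(t)$, it is at most $\e^{-ct}$. Splitting the energy balance at $|m|^2=c/\nu$ gives
\[
\frac{\dd}{\dd t}\EE\|f\|^2=-2\nu\,\EE\|\nabla f\|^2\leq-2c\,\EE\|f\|^2+C_\nu\e^{-ct}\;,
\]
which proves the first claim. Summing it over the images under $\Phi_1$ of an orthonormal basis, we obtain
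\[
\EE\bigl(\|\Phi_{t+1}\|_{\rm HS}^2\,\big|\,W|_{[0,1]}\bigr)\leq C_\nu\e^{-ct}\|\Phi_1\|_{\rm HS}^2\;.
\]
The right-hand side is almost surely finite, and the second claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Under $\mu$, the coordinates with $|m_\iota|_\infty\leq1$ have an absolutely continuous law and are independent of the others. By Lemma~\ref{lem:transversal}, almost every $\Sigma$ is non-degenerate, so Lemma~\ref{lem:upper} gives the upper bound for every $\nu>0$.

Since $\lambda_\nu\geq-\gamma_\nu$, Proposition~\ref{prop:generic} implies \eqref{eq:prob}. Let $\cN=\{\nu\in(0,1):\gamma_\nu(\Sigma)>|\log\nu|^{C_d}\}$. By Fubini's theorem and the same proposition,
\[
\int\Bigl(\int_{\cN}\nu^{-q}\,\dd\nu\Bigr)\dd\mu(\Sigma)<\infty\;,\qquad\forall\,q\in\NN\;.
\]
For almost every $\Sigma$, all of the inner integrals are therefore finite, and $|\cN\cap(0,r)|\leq r^q\int_\cN\nu^{-q}\,\dd\nu$. This proves the theorem. Remark~\ref{rem:scale} follows from the definition of $\gamma_\nu$, together with Jensen's inequality and the first claim of Lemma~\ref{lem:upper}.
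\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
By truncation and Lemma~\ref{lem:transversal}, every smooth family can be approximated in $C^\infty$ by a non-degenerate family $\Sigma'$ of some finite degree $R\geq1$. Take $N=52dR$ and $\Sigma=\Sigma'+\eps\eta$. As $\eps\to0$, this family converges to $\Sigma'$ in $C^\infty$, and it is non-degenerate for small $\eps$. Lemma~\ref{lem:upper} then gives the upper bound, and \eqref{eq:uniform} gives $\lambda_\nu(\Sigma)\geq-K$ for all $\nu\in(0,1]$.
\end{proof}

\appendix
\section{Auxiliary Results}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:holo}]
Write $\sigma_k\cdot\nabla=A_k=a_k+ib_k$, where $a_k$ and $b_k$ are real divergence-free vector fields, viewed as antisymmetric operators on complex $L^2$. Since $A_k+A_k^*=2ib_k$, we have
\[
\Re\la f,A_k^2f\ra+\|A_kf\|^2=2\Re\la ib_kf,A_kf\ra\leq2\|b_kf\|^2+|\la f,[a_k,b_k]f\ra|\;.
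\]
For an admissible family, the coefficients of the $b_k$ have total $C^1$ norm at most $C\nu$, and those of the first-order operators $[a_k,b_k]$ have total supremum norm at most $CM\nu$. For small $\nu$, it follows that
\begin{equation}\label{eq:parabolic}
-2\nu\|\nabla f\|^2+\sum_k\bigl(\Re\la f,A_k^2f\ra+\|A_kf\|^2\bigr)\leq-\nu\|\nabla f\|^2+\|f\|^2\;.
\end{equation}
This is the coercivity condition of the variational theory of SPDEs, see \cite[Chapter~4]{LR15}. Under it, the linear equation \eqref{eq:complex} has a unique solution in $L^2(\Omega\times[0,T];H^1)$ with continuous paths in $L^2$, which is the weak limit of its Fourier--Galerkin approximations. By \eqref{eq:parabolic}, the solution and the approximations all satisfy $\EE\|f(T)\|^2\leq\e^T$. Testing the equation against a Fourier mode shows that the values at time $T$ also converge weakly in $L^2(\Omega;L^2)$.

Along a line $\Sigma+z\Sigma'$, each Galerkin approximation solves a finite-dimensional linear SDE whose coefficients are polynomials in $z$. By Picard iteration, its value at time $T$ is an entire function of $z$ with values in $L^2(\Omega;L^2)$. The bounded weak limit $F(z)=f^{\Sigma+z\Sigma'}(T)$ is therefore holomorphic for $|z|<A$.

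Write $F(z)=\sum_lF_lz^l$. Cauchy's estimates show that $\sum_l\|F_l\|r^l$ is an integrable random variable for each $r<A$. Almost surely, the series thus defines a holomorphic function with values in $L^2$, and $\log\|F(z)\|$ is subharmonic or identically $-\infty$. It has an integrable upper bound on each smaller disc. By Fatou's lemma and Fubini's theorem, its expectation is upper semicontinuous and satisfies the sub-mean value inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
In polar coordinates centred at $\xi_0$, a uniform point of $\cB$ can be written as $\xi_0+t(\xi-\xi_0)$, where $\xi\in\partial\cB$ is random and $t$ is independent of $\xi$, with density $Dt^{D-1}\leq D$ on $[0,1]$. It is thus enough to prove that
\begin{equation}\label{eq:oned}
\|v(t)\|_{L^q}\leq\Bigl(1+C\,\frac{q+\log D}{\log A}\Bigr)v(0)\;,
\end{equation}
for every non-negative superharmonic function $v$ on $\{|z|<A\}$ with $v(0)<\infty$.

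By the Riesz decomposition theorem \cite[Chapter~4]{AG01}, such a function is the sum of a non-negative harmonic function and of an integral, against a positive measure in $\omega$, of the Green functions
\[
g_\omega(z)=\log\Bigl|\frac{A^2-\bar\omega z}{A(z-\omega)}\Bigr|\;,\qquad0<|\omega|<A\;.
\]
By Minkowski's inequality, we may check \eqref{eq:oned} for each of these functions separately. The harmonic part, and $g_\omega$ for $|\omega|\geq\sqrt A$, are non-negative and harmonic on $\{|z|<\sqrt A\}$. For them, Harnack's inequality gives \eqref{eq:oned} with the factor $(\sqrt A+1)/(\sqrt A-1)\leq1+C/\log A$.

If $|\omega|<\sqrt A$, then $g_\omega(0)\geq\frac12\log A$. Since $|\omega|\leq1+|t-\omega|$, we also have
\[
0\leq g_\omega(t)\leq g_\omega(0)+1+\log\bigl(1+|t-\omega|^{-1}\bigr)\;.
\]
The event $|t-\omega|<s$ has probability at most $2Ds$, so the last term has $L^q$ norm at most $\log(1+2D)+Cq$. This proves \eqref{eq:oned}.
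\end{proof}

\end{document}
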